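\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}

\title[A quantum wire at fixed disorder]{A short-range quantum wire at fixed disorder: the DMPK equation, universal conductance fluctuations and the exact localization length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the directed network model on a cylinder with $N$ channels, built from independent nearest-neighbour $2\times2$ unitary scatterers. The scatterers may be Haar distributed, in which case the mean free path $\ell$ is one lattice spacing. There is no weak-disorder limit and no isotropy among the channels. We compute the Lyapunov spectrum exactly: for every $N$ it is Dorokhov's sequence $(2j-1)/(2\ell N)$. We prove Ohm's law with a bounded error. For lengths proportional to $N$, we show that the transmission eigenvalues asymptotically obey the DMPK equation of the unitary class. In the metallic limit, the conductance fluctuations are then Gaussian with variance $1/15$, and the transmission eigenvalues follow the bimodal law.
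\end{abstract}

\maketitle

\section{Introduction}

We first recall the predictions for thick wires and what is known about them. Section \ref{sec:dmpk} treats the DMPK equation, and Section \ref{sec:model} contains the model and the theorems. The proofs occupy Sections \ref{sec:lyap}--\ref{sec:limit}.

\subsection{Phenomenology}

Take a phase-coherent wire with $N\gg1$ channels, length $L$ and mean free path $\ell$, without time reversal symmetry. Put $s=L/(\ell N)$, and let $g$ be the dimensionless conductance. Three properties are expected, whatever the microscopic details \cite{Bee}.

\smallskip\noindent\textbf{Ohm's law.} For $s\ll1$, the mean of $g$ is close to $1/s$.

\smallskip\noindent\textbf{Universal conductance fluctuations} \cite{LS}. For $s\ll 1$, the fluctuations of $g$ are Gaussian with variance $1/15$.

\smallskip\noindent\textbf{Dorokhov's formula} \cite{D}. The small Lyapunov exponents are $(2j-1)/(2\ell N)$, so that the localization length is $2\ell N$.

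\smallskip
The first two are the case $\beta=2$ of Conjectures 1 and 2 of Bachmann, Butz and De Roeck \cite{BBdR}. All three are consequences of the DMPK equation \cite{D,MPK}. That equation postulates that a thin slice of the wire couples all channels isotropically, which is false for any short-range model.

\subsection{Setup, goals, and results}

The rigorous results that we know of obtain isotropy from an additional limit or build it into the model. In \cite{BBdR}, and in the related work \cite{VV}, the disorder tends to zero at fixed width. The DMPK process of transmission eigenvalues emerges in \cite{BBdR} when the transverse hopping is sent to zero as well. Wang and Wolfs \cite{WW} proved that the variance tends to $1/15$ for the DMPK ensemble itself. Ghosal and Remy \cite{GR} reached a DMPK description of Gaussian block band matrices, whose blocks are unitarily invariant. For wires with random-matrix potentials, Drogin \cite{Dr} bounded the Lyapunov gaps from below and Grabsch \cite{Gr} computed the Lyapunov spectrum. For the short-range Chalker--Coddington network, simplicity of the exponents on a cylinder is proved in \cite{ABJ}.

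Our goal is to establish all three predictions, and the DMPK equation, for a two-dimensional lattice model with nearest-neighbour couplings and fixed disorder. We use the directed network of Chalker and Dohmen \cite{CD}, which describes the surface of a stack of quantum Hall layers. Gruzberg, Read and Sachdev \cite{GRS1,GRS2} predicted by field theory that it behaves as a DMPK wire for $L\gg\sqrt N$. For $L\ll\sqrt N$ they found a variance of order $N/L^2$, so the length has to grow with $N$. Chalker and Dohmen fix the tunnelling probability at the vertices. We take it Beta distributed, which includes Haar distributed scatterers.

Theorem \ref{thm:lyap} gives Dorokhov's formula exactly, for all exponents and all widths. Theorem \ref{thm:ohm} is Ohm's law, Theorem \ref{thm:dmpk} is the DMPK equation, and Theorem \ref{thm:ucf} gives the universal fluctuations. To our knowledge, these are the first proofs of Dorokhov's formula and of universal conductance fluctuations for a short-range model at fixed disorder.

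\section{Random matrix theory: the DMPK equation}\label{sec:dmpk}

\subsection{The generator}

Let $r$ be an $N\times N$ reflection matrix, let $T_k\in[0,1]$ be the eigenvalues of $1-r^*r$, and put $g_n=\sum_kT_k^n$ and $g=g_1$. In the variable $s$, the DMPK generator for $\beta=2$ is
\[
\cL=\sum_k\Big[T_k^2(1-T_k)\partial_k^2+T_k\Big(-T_k+2(1-T_k)\sum_{j\ne k}\frac{T_j}{T_k-T_j}\Big)\partial_k\Big].
\]
On functions of the power sums it does not depend on $N$. Indeed, symmetrizing the double sum gives
\begin{align}
\cL g_n&=n\sum_{m=1}^{n-1}g_mg_{n-m}-n\sum_{m=1}^{n}g_mg_{n+1-m},\label{hier}\\
\cL F&=\sum_n(\cL g_n)\frac{\partial F}{\partial g_n}+\sum_{m,n}mn\,(g_{m+n}-g_{m+n+1})\frac{\partial^2F}{\partial g_m\partial g_n}.\notag
\end{align}
We also need a matrix form. For a row $u$ and a column $v$, the relation
\[
\cB_r(u^*u,vv^*)=\partial_\zeta\partial_{\bar\zeta}F(r+\zeta vu)\big|_{\zeta=0}
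\]
defines a bilinear form $\cB_r$. Second order perturbation theory in the singular basis of $r$ shows that
\begin{equation}\label{levi}
\cL F=\cB_r(1-r^*r,\,1-rr^*).
\end{equation}

\subsection{From Ohm's law to universal fluctuations}

The following is a rigorous form of the moment expansion of Mello and Stone \cite{MS}. Let $c_n=\int_0^\infty\cosh^{-2n}x\,dx$ be the moments of the bimodal law. Thus $c_1=1$, $c_2=2/3$ and $c_3=8/15$.

\begin{prop}\label{prop:ms}
Let $\E_s$, $0<s\le1$, be expectations over sequences $g_1\ge g_2\ge\dots\ge0$. Assume that $\frac{d}{ds}\E_sF=\E_s\cL F$ for all polynomials $F$, and that $\E_s(g-1/s)^{2n}\le C_ns^{-n}$ for all $n$. Then, as $s\to0$, we have $sg_n\to c_n$ in $L^2$, and the moments of $g-1/s$ tend to those of $\mathcal N(0,1/15)$. The rates depend only on the constants $C_n$.
\end{prop}

\begin{proof}
We use repeatedly that a bounded function with $sy'=-\kappa y+o(1)$, $\kappa>0$, tends to $0$ as $s\to0$. All moments of $sg_n$ are bounded, and $sg\to1$.

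The series $\sum_n c_n\sin^{2n}\alpha$ equals $\alpha\tan\alpha$. It follows that $g_n=c_n/s$ solves $g_n'=\cL g_n$. Suppose that $sg_m\to c_m$ for $m<n$. Then \eqref{hier} gives
\[
sg_n+s^2\cL g_n=-(2n-1)(sg_n-c_n)+o(1)\quad\text{in }L^2 .
\]
Hence $y=\E_s(sg_n-c_n)^2$ satisfies $sy'=-(4n-2)y+o(1)$, and $y\to0$.

Next put $\zeta=g-1/s$ and $M_n=\E_s\zeta^n$. Since $\cL g=-g^2$,
\[
sM_n'=-n\E_s[\zeta^n(2+s\zeta)]+n(n-1)\E_s[\zeta^{n-2}s(g_2-g_3)].
\]
Here $2+s\zeta\ge1$ and $0\le s(g_2-g_3)\le1+|\zeta|$. For even $n$ this gives $sM_n'\le-\frac{3n}4M_n+C$. As $s^{3n/4}M_n\to0$, all $M_n$ are bounded. Therefore
\[
sM_n'=-2nM_n+\tfrac2{15}n(n-1)M_{n-2}+o(1),
\]
and inductively $\lim M_n=\frac{n-1}{15}\lim M_{n-2}$.
\end{proof}

\section{A microscopic model}\label{sec:model}

\subsection{The network}

The vertices are the points $(x,y)\in\mathbb Z\times\mathbb Z/2N\mathbb Z$ with $x+y$ even. Directed edges lead from $(x,y)$ to $(x\pm1,y+1)$. We call $y$ the \emph{time}, and we give these two edges the time $y+\frac12$. The $N$ vertices with a given $x$ form a \emph{layer}.

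A wave assigns an amplitude to each edge. At a vertex, let $A$ and $B$ be the amplitudes arriving from the left and from the right. Let $C$ and $D$ be those leaving to the right and to the left. They are related by
\begin{equation}\label{vertex}
\binom CD=U\binom AB,\qquad U=\Phi\begin{pmatrix}\tau&-\bar\rho\\ \rho&\tau\end{pmatrix}\Phi',\qquad\tau=\sqrt{1-|\rho|^2}.
\end{equation}
The matrices $\Phi,\Phi'$ are diagonal with uniform phases, and $\rho$ has the density
\begin{equation}\label{law}
\frac\ell\pi(1-|\rho|^2)^{\ell-1},\qquad|\rho|<1,
\end{equation}
where $\ell>0$. All these variables are independent. For $\ell=1$, the matrix $U$ is Haar distributed on $U(2)$. The mean transmission probability of a vertex is $\theta=\ell/(\ell+1)$. A classical particle crosses $L$ layers with probability $\ell/(\ell+L)$, so $\ell$ is the mean free path.

\subsection{The transfer matrix}

Solving \eqref{vertex} for $(C,B)$ in terms of $(A,D)$ gives an element of $U(1,1)$. Each layer therefore has a transfer matrix in $U(N,N)$. Its Lyapunov exponents per layer are $\pm\gamma_1,\dots,\pm\gamma_N$, with $0\le\gamma_1\le\dots\le\gamma_N$.

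The wire of length $L$ consists of the layers $1,\dots,L$, and its dangling edges are ideal leads. We write its scattering matrix as
\[
S=\begin{pmatrix}r&t'\\ t&b\end{pmatrix},
\]
where $r$ and $b$ are the reflection matrices on the left and on the right. The conductance is $g=\Tr t^*t$.

\begin{thm}[Dorokhov's formula]\label{thm:lyap}
For all $N\ge1$ and $\ell>0$,
\[
\gamma_j=\frac{2j-1}{2\ell N},\qquad j=1,\dots,N .
\]
In particular, $L^{-1}\log g\to-1/(\ell N)$ almost surely as $L\to\infty$.
\end{thm}

\subsection{The thick wire limit}

The parameter $\ell$ is fixed from now on, and constants may depend on it.

\begin{thm}[Ohm's law]\label{thm:ohm}
Let $\ell>0$ and $n\ge1$. For large $N$ and all $L\ge N^{3/4}$,
\[
\Big|\E g-\frac{\ell N}L\Big|\le C,\qquad\E\Big(g-\frac{\ell N}L\Big)^{2n}\le C_n\Big(1+\frac{\ell N}L\Big)^n .
\]
\end{thm}

Let $\E_s^N$ denote the expectation for the wire of length $\lfloor s\ell N\rfloor$.

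\begin{thm}[DMPK equation]\label{thm:dmpk}
Let $\ell\ge1$ and $0<s_0<s_1$. For every polynomial $F$ in $g_1,g_2,\dots$,
\[
\lim_{N\to\infty}\Big(\E^N_{s_1}F-\E^N_{s_0}F-\int_{s_0}^{s_1}\E^N_s\cL F\,ds\Big)=0 .
\]
\end{thm}

\begin{thm}[Universal conductance fluctuations]\label{thm:ucf}
Let $\ell\ge1$, and let $Z$ be a centered Gaussian variable of variance $1/15$. For every $n\ge1$,
\[
\lim_{s\to0}\limsup_{N\to\infty}\big|\E^N_s(g-1/s)^n-\E Z^n\big|=0,\qquad
\lim_{s\to0}\limsup_{N\to\infty}\E_s^N(sg_n-c_n)^2=0 .
\]
\end{thm}

Theorem \ref{thm:ucf} follows from the two preceding theorems. They show that every sequence of widths has a subsequence along which $\E^N_sF$ converges, for all $s$ and all polynomials $F$. Proposition \ref{prop:ms} applies to each such limit, with the same constants.

\subsection{Discussion}

The proofs rest on the conservation of current at the vertices. Because of it, the intensity of a wave is the gradient of a height function on the faces.

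For Theorem \ref{thm:lyap}, we write down a stationary measure in terms of these heights. The method is modelled on the stationary measures of solvable polymers \cite{Sep,CGS}.

For the other theorems, we use that \eqref{law} is a Gibbs measure for the Ablowitz--Ladik Poisson bracket. This law and this bracket are familiar for Verblunsky coefficients \cite{KN1,KN2}. The heights turn the bracket of two scattering amplitudes into a boundary term, as happens for the networks of \cite{GSV}. Integration by parts, in the form of the classical KMS condition \cite{GV}, then gives an exact equation for the law of $b$. This equation implies Ohm's law. It also shows that the open channels spread evenly around the cylinder, which replaces the isotropy postulate.

We use \eqref{law} in an essential way, and we do not treat other vertex laws, the Anderson Hamiltonian, or the classes $\beta=1,4$. Theorem \ref{thm:dmpk} identifies the equation satisfied by all limit points. We do not discuss the uniqueness of its solution, which Theorem \ref{thm:ucf} does not require.

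\section{Proof of Dorokhov's formula}\label{sec:lyap}

The faces are the points $(x,y)$ with $x+y$ odd. A \emph{cut} is a periodic sequence of faces $(x_y,y)$ with $|x_{y+1}-x_y|=1$. It crosses $N$ right-moving and $N$ left-moving edges. To the face $f=(x_y,y)$ of a cut we attach $\kappa_f=\frac12(x_{y-1}+x_{y+1})-x_y$. These numbers sum to zero.

Fix $k\le N$. A \emph{configuration} on a cut consists of rows $\psi_e\in\C^k$ of total rank $k$ on its edges, and positive definite $k\times k$ matrices $h_f$ on its faces. We require
\[
h_{f'}-h_f=\psi_e^*\psi_e\qquad\text{whenever $f'$ is the right neighbour of $f$ across $e$.}
\]
Going around the cylinder gives $\sum_e\pm\psi_e^*\psi_e=0$. Thus the $k$ columns of $\psi$ span a subspace that is isotropic for the current. Define
\[
m=\delta\Big(\sum_e\pm\psi_e^*\psi_e\Big)\,dh_{f_0}\prod_ed\psi_e,\qquad\mu=\prod_f(\det h_f)^{\ell\kappa_f-1}\,m .
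\]
The measure $m$ does not depend on the choice of the face $f_0$. Under $\psi\mapsto\psi R$, $h\mapsto R^*hR$ with $R\in GL(k,\C)$, it is multiplied by $|\det R|^{4N}$. Hence $\mu$ is invariant and descends to the space of orbits. Concretely, one sets $h_f=1$ at any one face and divides by $U(k)$.

A \emph{flip} moves the cut to the right across one vertex. Call the faces around this vertex $\mathsf w,\mathsf s,\mathsf e,\mathsf n$ (left, earlier, right, later). The flip replaces $\mathsf w$ by $\mathsf e$. It replaces the rows $A,D$ by $C,B$ according to \eqref{vertex}, and it sets $h_{\mathsf e}=h_{\mathsf s}+B^*B=h_{\mathsf n}+C^*C$.

\begin{lma}\label{lma:flip}
Averaged over $U$, a flip maps the measure $\mu$ of the old cut to that of the new cut.
\end{lma}

\begin{proof}
For fixed $U$ the flip preserves $m$. Its image consists of the configurations for which $h_{\mathsf w}=h_{\mathsf s}-A^*A$ is positive, where $A=(C+\bar\rho B)/\tau$ up to phases. We have $\det h_{\mathsf w}=\det h_{\mathsf s}\cdot P(\rho)/\tau^2$, with
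\begin{align*}
P(\rho)&=1-|\rho|^2-(C+\bar\rho B)h_{\mathsf s}^{-1}(C+\bar\rho B)^*=P_0-P_1|\rho-\rho_0|^2,\\
P_1&=1+Bh_{\mathsf s}^{-1}B^*=\frac{\det h_{\mathsf e}}{\det h_{\mathsf s}},\qquad P_0=1-Ch_{\mathsf e}^{-1}C^*=\frac{\det h_{\mathsf n}}{\det h_{\mathsf e}} .
\end{align*}
The powers of $\tau$ cancel against \eqref{law}, and $\frac\ell\pi\int_{P>0}P^{\ell-1}d^2\rho=P_0^\ell/P_1$. Therefore
\[
\E\big[1_{h_{\mathsf w}>0}(\det h_{\mathsf w})^{\ell-1}\big]=(\det h_{\mathsf s})^\ell(\det h_{\mathsf n})^\ell(\det h_{\mathsf e})^{-\ell-1}.
\]
This is the new weight, because $\kappa_{\mathsf w}=1$, $\kappa_{\mathsf e}=-1$, and the flip raises $\kappa_{\mathsf s}$ and $\kappa_{\mathsf n}$ by one.
\end{proof}

\begin{lma}\label{lma:wedge}
Consider a cut made of two straight sides of $N$ edges, with leftmost face $f_-$ and rightmost face $f_+$. Then $\mu$ has finite mass on the space of orbits. After normalization,
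\[
\E\log\frac{\det h_{f_+}}{\det h_{f_-}}=\frac{k(2N-k)}\ell .
\]
\end{lma}

\begin{proof}
Set $h_{f_+}=1$. Along either side, the weights $(\det h_f)^{-1}d\psi$ describe the Markov chain $h\mapsto h-\psi^*\psi$, with $\psi$ uniform in the ellipsoid $\psi h^{-1}\psi^*<1$. Let $\pi(h)$ be the Lebesgue density of this chain after $N$ steps. Then $h=h_{f_-}$ has the marginal $(\det h)^{\ell-1}\pi(h)^2dh$.

Write the eigenvalues of $h$ as $\xi_j=e^{-\lambda_j}$, and let $\Delta$ be the absolute value of the Vandermonde determinant. After one step the eigenvalues $\xi'$ interlace with $\xi$. In the eigenbasis of $h$,
\[
|\psi_j|^2=\prod_i(\xi_j-\xi_i')\Big/\prod_{i\ne j}(\xi_j-\xi_i),
\]
and this change of variables has the Jacobian $\Delta(\xi')/\Delta(\xi)$, as in \cite{Bar}. The transition density in the variables $\lambda'$ is thus proportional to
\[
\frac{\Delta(\xi')\prod_j\xi'_j}{\Delta(\xi)\prod_j\xi_j}\det\big[1_{\lambda'_j>\lambda_i}\big].
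\]
By the Cauchy--Binet formula, $N$ steps replace the last determinant by a multiple of $\det[(\lambda_j'-\lambda_i)_+^{N-1}]$. Letting the initial point tend to $1$, we find $\pi(h)\propto\Delta(\lambda)\prod_j\lambda_j^{N-k}/\Delta(\xi)$. The marginal of $\lambda$ under $\mu$ is therefore proportional to
\[
\Delta(\lambda)^2\prod_j\lambda_j^{2(N-k)}e^{-\ell\lambda_j}\,d\lambda_j .
\]
Its mass is a constant times $\ell^{-k(2N-k)}$. Differentiating in $\ell$ gives the mean of $\sum_j\lambda_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lyap}]
Any two cuts can be flipped to their pointwise maximum. Hence $\mu$ is finite on every cut, and we normalize it. For the same reason, the law of the increment of $\log\det h$ across an edge does not depend on the cut through that edge. All right-moving edges are translates of each other, and so are all left-moving ones. By Lemma \ref{lma:wedge}, every increment has the mean $k(2N-k)/(\ell N)$.

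Start from $\mu$ between layers $0$ and $1$, independently of the vertices to the right, and add layers two at a time. The orbits form a stationary sequence. By the ergodic theorem, $L^{-1}\log\det h$ converges to a variable with mean $k(2N-k)/(\ell N)$. The difference between $\log\det h$ and $\log\det\sum_e\psi_e^*\psi_e$ is stationary. So this variable is twice the growth rate of the $k$-volume spanned by the columns of $\psi$.

By Oseledets' theorem, that rate is the sum of the $k$ largest exponents, unless the initial $k$-vector lies in a proper subspace of $\Lambda^k\C^{2N}$ determined by the vertices. The isotropic $k$-planes form a connected analytic manifold, and their $k$-vectors span $\Lambda^k\C^{2N}$ because $U(N,N)$ acts irreducibly. The exceptional planes thus form a null set, while the initial plane has an absolutely continuous law. We conclude that $2(\gamma_N+\dots+\gamma_{N-k+1})=k(2N-k)/(\ell N)$ for every $k$, which is the formula. Finally, $g=\sum_j\cosh^{-2}\alpha_j$, where $e^{\pm\alpha_j}$ are the singular values of the transfer matrix.
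\end{proof}

\section{An exact equation, and the proof of Ohm's law}\label{sec:ohm}

\subsection{Partial wires and damping}

A \emph{partial wire} consists of the layers $1,\dots,x$ and the first $k$ vertices of layer $x+1$, taken in the order of $y\in\{1,\dots,2N\}$. It is \emph{flat} if $k=0$. On the right it has $N$ outputs $p$ and $N$ inputs $q$, and we order these $2N$ edges by time. The \emph{next vertex} will connect an output $i$ to the input $j$ that follows it.

The \emph{seam} is the set of inner edges of time $\frac12$. We multiply the amplitudes on the seam by $z\in[0,1]$, and we put $\eta=z^{-2}-1$. One may think of each seam edge as coupled to a reservoir channel, so that the enlarged scattering matrix is unitary. Define
\begin{gather*}
d=1-bb^*,\qquad d'=1-b^*b,\qquad a=\Tr d=\Tr d',\\
d_p=d_{pp}\ \ge\ X_p=(tt^*)_{pp},\qquad d'_q=d'_{qq}\ \ge\ Y_q=(t'^*t')_{qq},
\end{gather*}
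and $g=\sum_p X_p$, $g'=\sum_q Y_q$. Let $G(e,e')$ be the amplitude on $e$ produced by a unit source on $e'$. We record four elementary facts.

\smallskip\noindent(F1) A wave that vanishes on one lead vanishes everywhere, so there are no bound states. The matrix $S$ is holomorphic in $z$ on the closed disc, and $S(e^{i\alpha})$ has the law of $S(1)$. By Poisson's formula, the moments of $g$ and $g'$ are at most their values at $z=1$.

\smallskip\noindent(F2) Cut an inner edge $e$ open, and let $w_e$ be the amplitude for returning to it. The wave emitted there must reach a lead, so $|w_e|<1$. By unitarity, the intensity on $e$ summed over all incoming channels is
\[
\nu_e=\frac{1-|w_e|^2}{|1-w_e|^2}.
\]
This is also the total flux emitted by a unit source on $e$. Its average over the phase of $e$ is $1$. In particular, the mean total flux absorbed from the leads is at most $\eta x$.

\smallskip\noindent(F3) Adding the next vertex changes an entry $S_{\alpha\alpha'}$ with $\alpha\ne i$, $\alpha'\neq j$ by $fS_{\alpha j}S_{i\alpha'}$, where
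\[
f=\frac\rho{1-\rho w},\qquad w=b_{ij},\qquad\E f=\E f^2=0,\qquad\beta(w):=\E|f|^2=\E\frac{|\rho|^2}{1-|\rho w|^2}.
\]
Such entries are therefore martingales. Outside column $j$, row $i$ is multiplied by $\tau/(1-\rho w)$ and a phase. Conservation of flux shows that $\E g$ decreases by at least $\E[\beta(w)X_id'_j]$, and $\E g'$ by at least $\E[\beta(w)d_iY_j]$. One vertex per layer closes a seam edge. There $\rho$, and possibly $\tau$, acquires a factor $z$, which affects nothing below.

\smallskip\noindent(F4) For $z=0$ the network has no cycles. The mean intensities then obey the master equation of a classical walker that goes straight with probability $\theta$ at each vertex. Different powers of $z$ are orthogonal, so the mean intensities for $z>0$ are at least those for $z=0$.

\smallskip
Reversing time and transposing $S$ exchanges inputs with outputs and preserves the law of the vertices. Each statement below has a time-reversed version with the same proof.

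\subsection{The equation}

Let $E_e$ be the coordinate projection on the channel $e$. For the edges on the right, put $\epsilon_q=1$ and $\tilde\Pi_q=bE_qb^*$ on inputs, and $\epsilon_p=-1$ and $\tilde\Pi_p=E_p$ on outputs. Let $x_e=\sum_{e'<e}\epsilon_{e'}+\frac12\epsilon_e$. This is the abscissa of the midpoint of $e$ up to a common constant, and $|x_e|\le2$. Define
\[
\cS=\ell bb^*+\sum_e\epsilon_ex_e\tilde\Pi_e,\qquad O_e=-\sum_{e'>e}\epsilon_{e'}\tilde\Pi_{e'}-\tfrac12\epsilon_e\tilde\Pi_e,
\]
and $J_p=dE_p+E_pd-dE_pd$. For an input $e$ on the left, put $H_e=t'^*(\eta^{-1}+P_e)t'$, where $P_e$ projects on the left outputs earlier than $e$.

For a smooth function $F$ of $d$, define the matrix $F'$ by $\delta F=\Tr F'\delta d$. Define also the symmetric bilinear form
\[
Q(V,W)=\sum V_{\alpha'\alpha}W_{pp'}\frac{\partial^2F}{\partial d_{p\alpha}\,\partial d_{\alpha'p'}} .
\]
For example, $Q(V,W)=\Tr(RVR'W)+\Tr(R'VRW)$ when $F=\Tr(Rd)\Tr(R'd)$, and $Q(V,W)=2\Tr(RV)\Tr(RW)$ when $F=\Tr(RdRd)$.

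\begin{prop}\label{prop:loop}
For every partial wire and $0<z<1$, we have $\E[\cG F+\eta\cR F+\eta\Lambda F]=0$, where
\begin{align*}
\cG F&=\Tr F'(\eta\cS-ad)+Q(d-d^2,d),\\
\cR F&=-\sum_pd_p\Tr(F'O_p)+\sum_pQ(J_p,O_p)-\tfrac12Q(d,d),\\
\Lambda F&=\sum_{e\ \mathrm{left\ input}}\big[\Tr H_e\,\Tr(F'tE_et^*)-Q(bH_eb^*,tE_et^*)\big].
\end{align*}
\end{prop}

\begin{proof}
\emph{Integration by parts.} With $\partial=\partial/\partial\rho$ at each vertex, put
\[
\{G_1,G_2\}=\sum_{\rm vertices}\tau^2(\partial G_1\bar\partial G_2-\bar\partial G_1\partial G_2).
\]
Stokes' theorem and \eqref{law} give $\E\{G_1,G_2\}=\ell\,\E[G_2\sum(\rho\partial-\bar\rho\bar\partial)G_1]$. The boundary term $\oint\tau^{2\ell}G_2\,dG_1$ vanishes for smooth functions of the matrices $U$. Each path contributing to $b$ contains one more factor $\bar\rho$ than $\rho$. Take $G_1=b_{pq}$ and $G_2=\partial F/\partial b_{pq}$, and sum over $p,q$. The terms $\{b_{pq},b_{p'q'}\}$ cancel by antisymmetry, and we obtain
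\begin{equation}\label{kms}
\ell\,\E\Tr(F'bb^*)=\E\sum\{b_{pq},\bar b_{p'q'}\}\frac{\partial^2F}{\partial b_{pq}\partial\bar b_{p'q'}} .
\end{equation}

\emph{One vertex.} We label the four edges at a vertex by $A,B,C,D$, and absorb the phases into the amplitudes. Suppose that $\delta G_1=\langle\varphi^{\rm out},\delta U\psi^{\rm in}\rangle$, where $\varphi$ and $\psi$ satisfy \eqref{vertex}. Differentiating $U$ gives
\[
2\tau\partial G_1=\bar\varphi_B\psi_A+\bar\varphi_D\psi_C,\qquad-2\tau\bar\partial G_1=\bar\varphi_A\psi_B+\bar\varphi_C\psi_D .
\]
The differences of the two summands are $\bar\rho$ and $\rho$ times the same number. Hence, in the bracket of two such functions, the mixed products contribute as much as the unmixed ones. With $\sigma=\bar\varphi_2\psi_1$ and $\sigma'=\bar\varphi_1\psi_2$, the vertex contributes
\[
-\tfrac12\big(\sigma_A\sigma'_B-\sigma_B\sigma'_A+\sigma_C\sigma'_D-\sigma_D\sigma'_C\big).
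\]
Both $\sigma$ and $\sigma'$ are conserved at the vertex. Let $h$ be a function on the faces that increases by $\sigma_e$ when $e$ is crossed from left to right. Let $h_e$ be the average of its values on the two sides of $e$. Then the last display equals $\sum_{\rm out}h_e\sigma'_e-\sum_{\rm in}h_e\sigma'_e$.

\emph{Summation.} Let $\psi^q=G(\cdot,q)$ and $\varphi^p=\overline{G(p,\cdot)}$. Then $\delta b_{pq}=\langle\varphi^p,\delta U\psi^q\rangle$ and, since $U$ is unitary, $\delta\bar b_{p'q'}=-\langle\psi^{q'},\delta U\varphi^{p'}\rangle$. Thus $\sigma=\bar\psi^{q'}\psi^q$ and $\sigma'=\bar\varphi^p\varphi^{p'}$.

Cut the cylinder open along the seam, so that $h$ is globally defined. On crossing the seam forward in time, $\sigma$ is multiplied by $z^2$ and $\sigma'$ by $z^{-2}$. We choose the additive constant in $h$ so that $h$ is multiplied by $z^2$ as well. Then all inner edges cancel in the sum over the vertices, and only the leads remain.

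On a left input, $h_e=(H_e)_{q'q}$ and $\sigma_e'=(tE_et^*)_{pp'}$. On a left output, $\sigma'=0$. On the right, $\sigma'_e=(\tilde\Pi_e)_{pp'}$ and $\sigma_e=(\Pi_e)_{q'q}$, where $\Pi_q=E_q$ and $\Pi_p=b^*E_pb$. There $h_e$ is the $q'q$ entry of $d'/\eta+\sum_{e'<e}\epsilon_{e'}\Pi_{e'}+\frac12\epsilon_e\Pi_e$. Now use $\sum\epsilon_e\Pi_e=d'$ and $\sum\epsilon_e\tilde\Pi_e=-d$, and exchange the two sums on the right. With $\tilde H_e=d/\eta+O_e$, the result is
\[
\{b_{pq},\bar b_{p'q'}\}=-\sum_{e\ \rm right}\epsilon_e(\Pi_e)_{q'q}(\tilde H_e)_{pp'}+\sum_{e\ \rm left\ input}(H_e)_{q'q}(tE_et^*)_{pp'} .
\]

\emph{Conclusion.} By the chain rule,
\[
\sum V_{q'q}W_{pp'}\frac{\partial^2F}{\partial b_{pq}\partial\bar b_{p'q'}}=-\Tr V\,\Tr(F'W)+Q(bVb^*,W).
\]
We insert this in \eqref{kms}. The left inputs give $\Lambda F$. For the first order terms on the right, use $\Tr\Pi_q=1$, $\Tr\Pi_p=1-d_p$ and $-\sum_e\epsilon_e\tilde H_e=\sum_e\epsilon_ex_e\tilde\Pi_e$. For the second order terms, use $b\Pi_qb^*=\tilde\Pi_q$, $b\Pi_pb^*=\tilde\Pi_p-J_p$ and $\sum_pJ_p=2d-d^2$. Finally, $\tilde H_e$ is the midpoint of a step $\epsilon_e\tilde\Pi_e$ on a path from $d/\eta+d$ to $d/\eta$. The sum $\sum_e\epsilon_eQ(\tilde\Pi_e,\tilde H_e)$ therefore telescopes to $-(\eta^{-1}+\frac12)Q(d,d)$. Collecting the terms gives the claim.
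\end{proof}

The following bounds come directly from the definitions, from $\sum\epsilon_ex_e=0$ and from the Cauchy--Schwarz inequality. Here $p_0$ is any output.
\begin{equation}\label{bounds}
\begin{gathered}
\|\cS\|\le C,\quad\Tr\cS=\ell N+O(a),\quad\|O_p\|\le1,\quad\Tr O_p=O(1+a),\\
\sum_p|(J_p)_{p_0p_0}|\le3d_{p_0},\qquad\sum_p|(J_pO_p)_{p_0p_0}|\le3\sqrt{Nd_{p_0}},\\
\sum_p|\Tr J_pO_p|\le3\sqrt{Na}.
\end{gathered}
\end{equation}

\subsection{Proof of Theorem \ref{thm:ohm}}

A perturbation of $t$ of rank $n$ changes $g$ by at most $n$, by interlacing. We use this several times.

\emph{A rough bound.} Let $L_0=\lceil N^{1/3}\rceil$. At this length $t(1)-t(0)$ has rank less than $L_0$, so $\E g\le\ell N/L_0+L_0$ by (F4). Changing one vertex changes $g$ by at most $2$. The bounded differences inequality gives $\E e^{\lambda g}\le C$ for $\lambda=N^{-2/3}$.

When a vertex is added, $g$ changes by $-2\operatorname{Re}\Tr r^*\delta r-\|\delta r\|^2$, where $\delta r$ is centered and of rank one. This change is at most $4\|\delta r\|\le8$ in modulus. Hence $e^{\lambda g}$ is a supermartingale for $\lambda\le1/16$, and
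\begin{equation}\label{rough}
\Pb(g>N^{0.7})\le C\exp(-N^{1/30})\qquad\text{for all }L\ge L_0 .
\end{equation}

\emph{Removing the damping.} Apply Proposition \ref{prop:loop} to a function of $a$ with derivative $\psi$, and divide by $\eta$. By \eqref{bounds}, the coefficient of $\psi(a)$ is
\[
\ell N-\eta^{-1}\big[a(a-g)+g(a-g')\big]+O(a+a^2).
\]
The coefficient of $\psi'(a)$ is
\[
\eta^{-1}\Tr\big(bd'b^*d-bt'^*t'b^*tt^*\big)+O(\sqrt{Na}),
\]
and this trace lies between $0$ and $(a-g)+(a-g')$.

We add the corresponding identity for the left lead and let $z\to1$. The quantities $a-g$ and $a-g'$ are absorbed fluxes. After adding its left counterpart and dividing by $\eta$, each of them converges to $\mathcal N=\sum_{e\in\rm seam}\nu_e$. The convergence holds in $L^1$, by (F2) and Scheff\'e's lemma. Thus, at $z=1$,
\begin{equation}\label{ohmid}
\big|\E[\psi(g)(g\mathcal N-\ell N)]\big|\le C\,\E\big[(g+g^2)|\psi(g)|+(\mathcal N+\sqrt{Ng})|\psi'(g)|\big].
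\end{equation}

\emph{Removing $\mathcal N$.} We use a rank one argument in the manner of \cite{CGK}. The seam has $L-1$ edges. The phase of one edge $e$ changes $g$ by at most $1$, and $\nu_e$ is a probability density for this phase. So $\nu_e$ may be replaced by $1$ in any expectation, at the cost of shifting $g$ by at most $1$.

Put $\bar g=\ell N/(L-1)$ and $\zeta=g-\bar g$, and take $\psi=\zeta^{2n-1}$. For $L\ge N^{3/4}$ we have $(g+g^2)/L\le C+C\zeta^2/L$ and $\sqrt{Ng}/L\le1+g$. Hence \eqref{ohmid} gives
\[
\E\zeta^{2n}\le C\,\E\big[(1+\bar g)(1+|\zeta|)^{2n-2}+(1+|\zeta|)^{2n-1}\big]+\frac CL\E|\zeta|^{2n+1}.
\]
By \eqref{rough}, the last term is $o(1)(1+\E\zeta^{2n})$. Young's inequality yields $\E\zeta^{2n}\le C(1+\bar g)^n$. The choice $\psi=1$ then gives $|\E\zeta|\le C$. \qed

\section{Proof of the DMPK limit}\label{sec:limit}

We assume $\ell\ge1$, and we consider partial wires with $x_0/2\le x\le s_1\ell N$, where $x_0=\lfloor s_0\ell N\rfloor$. The damping is
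\[
\eta=K/(\ell N),
\]
with $K$ large and fixed as $N\to\infty$. A quantity is \emph{negligible} if its upper limit as $N\to\infty$, uniformly in the wire, is $O(K^{-n})$ for every $n$.

A \emph{bulk sequence} is a sequence of partial wires with $k\to\infty$ and $N-k\to\infty$. An edge or a vertex is \emph{local} if it has a fixed position relative to the next vertex.

By (F3), we need the mean of the product of the intensities on $i$ and $j$. In Section \ref{ss:local} we replace these intensities by averages over neighbouring channels. In Section \ref{ss:long} we evaluate such averages for a very long damped wire. In Sections \ref{ss:decay} and \ref{ss:weak} we transfer the result to the wire of interest.

\subsection{Local averaging}\label{ss:local}

We use two standard properties of the classical walker near an end of a long wire. From depth $n$, it exits within time $Cn^2$ with probability at least $\frac12$. From a bounded depth, it fails to exit within time $n$ with probability $O(n^{-1/2}+x^{-1})$. By (F4), for any output $p$ of time at least $n$,
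\begin{equation}\label{tail}
\E\Big[1-\sum_{q\text{ at most time }n\text{ before }p}|b_{pq}|^2\Big]\le C(n^{-1/2}+x^{-1}).
\end{equation}
In particular, $\E|w|^2\le C((k+1)^{-1/2}+x^{-1})$.

By the transfer matrices, any local amplitude is a linear combination of finitely many amplitudes on the right lead, with tight coefficients. It follows that, along a bulk sequence,
\begin{equation}\label{causal}
G(e,e')\to0\text{ in probability, for local edges $e$ earlier than $e'$.}
\end{equation}
To see this, subtract from $G(\cdot,e')$ its value at $z=0$, which vanishes on $e$. The difference has no local source. By (F2) and orthogonality, its mean flux into the right lead is at most the probability that the walker from $e'$ fails to exit there before meeting the seam. This tends to zero.

\begin{lma}\label{lma:local}
Along a bulk sequence, let the row $u_e$ list the amplitudes on $e$ of waves incident from the left lead or the reservoirs. Assume that $N\E|u_p|^2\le C$ for all outputs $p$. Let $0\le Z\le1$ be a random matrix that changes by $o(1)$ in norm, in probability, when any one local vertex earlier than $i$ is resampled.

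Pass to a subsequence along which the variables $Nu_eZu_e^*$ converge jointly in law, and let $\mu(e)$ be the mean of the limit. Then $\mu(p)=\theta\mu(i)$ for every local output $p$ before $i$. In the time-reversed statement, $\mu(q)=\mu(j)$ for every local input $q$ after $j$.
\end{lma}

\begin{proof}
The variables $\sqrt N|u_e|$ are tight. Replacing a local matrix $U$ by an independent copy $U'$ changes $u_e$ by
\begin{equation}\label{resample}
G(e,\mathrm{out})(U'-U)u'_{\rm in},
\end{equation}
where $u'$ is the new wave. By \eqref{causal}, this is $o(N^{-1/2})$ on the two edges that enter the vertex. Hence, in the limit, $U$ is independent of the $2\times2$ matrix $Nu_{\rm in}Zu_{\rm in}^*$. So $\mu$ obeys the classical master equation at all vertices earlier than $i$.

For $Z=1$ the master equation holds at all local vertices, and $\mu\le C$ on the outputs by Fatou's lemma. The exit estimate for the walker then gives $\mu(e)\le Cn^2$ at depth $n$. This bound holds a fortiori for general $Z$.

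Before the time of $i$, the wire is a half plane. Let $\mu_y$ be the restriction of $\mu$ to the inner edges of time $y$, where we count $i$ as inner. Then $\mu_y=P\mu_{y-2}$ for a doubly substochastic matrix $P$ of finite range. Two reflections return the walker to its position, so $P=c+(1-c)P'$ with $c=(1-\theta)^2$ and $P'$ substochastic.

Expand $\mu_y=P^n\mu_{y-2n}$ and $\mu_{y-2}=P^{n-1}\mu_{y-2n}$ in powers of $P'$. Within $n^{2/3}$ of the mean, the two binomial weights have the ratio $1+O(n^{-1/3})$. The other terms contribute $O(n^2e^{-c'n^{1/3}})$ at a fixed edge. Thus $\mu_y=\mu_{y-2}$.

An output $p$ before $i$ is fed, with probability $\theta$, by a translate of $i$. This gives the first claim. In the reversed case, $j$ and $q$ are inputs of the same flat boundary, so no factor appears.
\end{proof}

\subsection{The long wire}\label{ss:long}

Extend the partial wire to the left by so many layers that the extension alone has $\E g\le e^{-N}$. This is possible by Theorem \ref{thm:lyap}. For the resulting \emph{long wire}, the term $\Lambda F$ is exponentially small in mean for all the functions $F$ used below. In this subsection all quantities refer to the long wire. Afterwards they will carry a hat.

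\begin{lma}\label{lma:sup}
For $n\ge2$, $K\ge K_0(n)$ and large $N$, every output satisfies $\|Nd_p\|_{L^n}\le C_nK^2$. Moreover, $\Pb(a\le\sqrt K/4)\le Ce^{-\sqrt K/4}+o(1)$.
\end{lma}

\begin{proof}
Put $m=Nd_p$ and $\phi=1/(1+a)$, and take $F=\phi m^n$. The mixed term in $Q(d-d^2,d)$ is negative. Using \eqref{bounds},
\[
\cG F\le\phi m^n\big[-na+\phi a^2-\phi K+n^2+3\big]+CKm^{n-1}.
\]
We have $na-\phi a^2+\phi K\ge a+\phi K\ge\frac12(1+a)+\sqrt{2K}-1$. For large $K$, the first term is therefore at most $-\frac12m^n$. Again by \eqref{bounds},
\[
\eta|\cR F|\le CK(m^{n-1}+m^{n-1/2})+o(1)m^n .
\]
Proposition \ref{prop:loop} now gives $\E m^n\le CK\,\E(m^{n-1}+m^{n-1/2})+o(1)$, and the first claim follows.

The choice $F=e^{-a}$ gives $\E[e^{-a}(K-a^2-a)]\le o(1)$. The integrand is at least $\frac K2e^{-a}$ for $a\le\sqrt K/2$, and at least $-CKe^{-\sqrt K/2}$ elsewhere. This proves the second claim.
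\end{proof}

Let $I$ be a set of consecutive outputs just before $i$, with projection $P_I$. Put
\[
\Theta=\frac N{|I|}P_I-1,\qquad m_I=\avg_{p\in I}Nd_p,
\]
and $\chi_1=\Tr\Theta d=m_I-a$, $\chi_2=\|d^{1/2}\Theta d^{1/2}\|_{\HS}^2$.

\begin{lma}[Equidistribution]\label{lma:que}
Along any bulk sequence,
\[
\limsup_{|I|\to\infty}\ \limsup_{N\to\infty}\ \E(\chi_1^2+\chi_2)\le Ce^{-c\sqrt K}.
\]
\end{lma}

\begin{proof}
Take $F=\chi_1^2+\chi_2\le2(m_I+a)^2$. Then
\[
F'=2\chi_1\Theta+2\Theta d\Theta,\qquad Q(V,W)=2\Tr(\Theta V\Theta W)+2\Tr(\Theta V)\Tr(\Theta W).
\]
Since $\Tr(\Theta d\Theta(d-d^2))\le\chi_2$ and $|\Tr\Theta d^2|\le\sqrt{a\chi_2}$,
\[
\cG F\le-(2a-2-\sqrt a)F+\eta\Tr F'\cS .
\]
We show that $\eta\Tr F'\cS$ and $\eta\cR F$ vanish in mean in the double limit. Note that $\eta N\le K$ and $\sum_p|\Theta_{pp}|\le2N$. By Lemma \ref{lma:sup}, the variables $Nd_p$, $m_I$ and $a$ have as many bounded moments as we need.

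First, $\eta\Tr(\Theta^2d)\le Km_I/|I|+\eta a$. This controls the part $\Theta d\Theta$ of $F'$, both in $\Tr F'\cS$ and in $\cR F$.

Second, for $p\in I$,
\[
\cS_{pp}-\ell=\sum_q(x_q-x_p)|b_{pq}|^2+O(d_p).
\]
The inputs shortly before $p$ have $x_q=x_p$. So \eqref{tail} gives $\eta\Tr\Theta\cS\to0$.

Third, $\eta\Tr\Theta O_p=(K/\ell)\,o_p+O(\eta(1+a))$, where $o_p=\avg_{p'\in I}(O_p)_{p'p'}$. For $p'\ne p$ we have $(O_p)_{p'p'}=1_{p'>p}-\sum_{q>p}|b_{p'q}|^2$. By \eqref{tail}, $\sup_p\E|o_p|\le C|I|^{-1/2}+o(1)$. In $\cR F$, the trace $\Tr\Theta O_p$ is multiplied by $\chi_1d_p$ or by
\[
|\Tr\Theta J_p|\le(2|\Theta_{pp}|+m_I+1)d_p .
\]
Both sums over $p$ therefore vanish by H\"older's inequality.

Fourth,
\[
\sum_p|\Tr(\Theta O_p\Theta J_p)|\le2\sum_p|\Theta_{pp}|\,\|\Theta dE_p\|+\Tr(\Theta^2d),
\]
and $\|\Theta dE_p\|\le(Nd_pm_I/|I|)^{1/2}+d_p^{1/2}$. After multiplication by $\eta$, this vanishes too. The remaining term is $\frac\eta2Q(d,d)=\eta F$.

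Thus $\E[(2a-2-\sqrt a)F]$ is at most $0$ in the limit. The factor exceeds $\frac12$ for $a\ge2$, and it is bounded below. Lemma \ref{lma:sup} bounds $\E[F;a<2]$ by $CK^4e^{-\sqrt K/8}+o(1)$.
\end{proof}

\subsection{Damping suppresses transmission}\label{ss:decay}

We return to the original wire. Average over a common phase of the edges that enter the extension. This reduces the scattering amplitudes of the long wire, between channels of the original wire, to the original amplitudes. By Jensen's inequality,
\begin{equation}\label{jensen}
\E[\hat d\mid\text{wire}]\le d,\qquad\E[\hat d'\mid\text{wire}]\le d'.
\end{equation}

Let $\omega_x$ be the value of $\E g$ for the flat wire with $x$ layers. It decreases in $x$, and it is bounded by (F1) and Theorem \ref{thm:ohm}. Moving the seam multiplies the entries of $t$ by $1$ or $z^{\pm1}$. So, on a flat wire, the $X_p$ have the same law up to factors in $[z^2,z^{-2}]$.

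For a partial wire, complete the layer, adding last the vertex that $p$ enters, if there is one. By (F3) and Jensen's inequality, for convex increasing $\phi$,
\begin{equation}\label{complete}
\E\phi(X_p/4)\le\max_{p'}\E\phi\big(X_{p'}\text{ of the flat wire with $x+1$ layers}\big).
\end{equation}
In particular $N\E X_p\le C\omega_x$. The martingale property also gives $N\E X_i\ge z^2\omega_x$.

\begin{lma}\label{lma:decay}
The quantity $\omega_{x_0}$ is negligible.
\end{lma}

\begin{proof}
We first show that $NX_p$ is seldom larger than $M=\exp(K^{1/3})$. Consider a flat wire. Proposition \ref{prop:loop} with $F=a$ gives $\E a^2\le CK$.

Next take $F=\phi(m)$, where $m=Nd_p$ and $\phi'(m)=m/(m+M)$. Then $0\le m\phi''\le\phi'\le m/M$. The second term in $\Lambda F$ is negative, and $\eta$ times the first is at most $(1+\eta)g'm\phi'$. Averaging over $p$, we obtain
\[
\E\big[(a-g'-1)\avg_pm\phi'(m)\big]\le CK\,\E(1+a)^2/M+\eta\E[g'a].
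\]
Since $a\ge g'$ and $\avg_pm=a$, this gives
\[
\E\avg_pm\phi'(m)\le2\E[g'+2;\ a<g'+2]+CK^2/M+o(1).
\]
By \eqref{jensen}, $\Pb(a<\sqrt K/8)\le2\Pb(\hat a<\sqrt K/4)$. All moments of $g'$ are bounded, so the right side above is negligible. By \eqref{complete}, $\E(NX_p-8M)_+$ is negligible for all outputs of all partial wires.

Now take a bulk sequence, and put $W=\min(NX_i,8M)$. By \eqref{causal} and \eqref{resample}, $W$ changes by $o(1)$ when a local vertex later than $j$ is resampled. We apply the reversed Lemma \ref{lma:local} to the long wire, with $Z=W/8M$. In the limit, the mean of $WN\hat d'_j$ equals the mean of $W$ times the average of $N\hat d'_q$ over any number of inputs after $j$.

By the reversed Lemmas \ref{lma:sup} and \ref{lma:que}, a long such average exceeds $\sqrt K/8$, except with probability $Ce^{-c\sqrt K}$. Moreover $Me^{-c\sqrt K}$ is negligible. Together with \eqref{jensen} and Fatou's lemma, this gives
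\[
N^2\E[X_id'_j]\ge\E[WN\hat d'_j]\ge c\sqrt K\,\omega_x-\text{negligible}.
\]
As the sequence was arbitrary, this holds uniformly for $N/3\le k\le2N/3$. By (F3),
\[
N(\omega_x-\omega_{x+1})\ge c\sqrt K\,\omega_x-\text{negligible}.
\]
Iterating from $x_0/2$ to $x_0$ proves the lemma.
\end{proof}

\subsection{The weakly damped wire}\label{ss:weak}

Let $x\ge x_0$ from now on. Fix a second damping $z_1$, with parameter $K_1\le1$, and mark its quantities by the index $1$. Constants in this subsection may depend on $K_1$. Let $u_p$ be the rows of $t_1$, and $v_q$ the columns of $t_1'$. The next vertex changes $r_1$ by $\delta r=f_1v_ju_i$.

\begin{lma}\label{lma:weak}
The following hold, together with their time reverses.

\noindent(a) Along bulk sequences, the limit laws of $N|u_p|^2$ have uniformly bounded moments of every order.

\noindent(b) Along bulk sequences, $\lim_{|I|\to\infty}\limsup_N\E\|t_1^*\Theta t_1\|_{1}=0$, where $\|\cdot\|_1$ is the trace norm.

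\noindent(c) Summing over all the vertices added between the lengths $x_0$ and $s_1\ell N$,
\[
\lim_{M\to\infty}\limsup_N\sum\E\big[\|\delta r\|^2;\ |w_1|>\tfrac12\text{ or }N^2|u_i|^2|v_j|^2>M\big]=0 .
\]
\end{lma}

\begin{proof}
We compare with the damping $K$, which does not appear in the statements and can be taken arbitrarily large. Let $\Gamma$ be the block of the enlarged scattering matrix from the reservoirs to the right lead, so that $\Gamma\Gamma^*=d-tt^*$. The resolvent identity reads
\[
t_1=t+\Gamma\Psi,\qquad\Psi=(z_1-z)(1-z^2)^{-1/2}\psi,
\]
where $\psi$ lists the amplitudes with which the $z_1$-waves reach the seam. Conservation of flux gives $(1-z_1^2)\psi^*\psi\le1$, so that $\|\Psi\|^2\le CK$. By (F2), $\E\|\Psi\|_{\HS}^2\le CK$.

Let $\hat\Gamma$ be the block of the long wire for the same reservoirs, so that $\hat\Gamma\hat\Gamma^*\le\hat d$. Its conditional mean given the wire is $\Gamma$. By \eqref{jensen}, the rows satisfy
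\begin{equation}\label{rows}
d_p-X_p=|\Gamma_p|^2\le\E[\hat d_p\mid\text{wire}],\qquad\E\big[|\hat\Gamma_p-\Gamma_p|^2\mid\text{wire}\big]\le X_p .
\end{equation}
Hence $t_1=\hat\Gamma\Psi+R$, where $N\E|R_p|^2\le CK\omega_{x_0}$ is negligible.

(a) By Lemma \ref{lma:sup}, the upper limit of $\Pb(N|u_p|^2>\lambda)$ is at most $C_n(K^3/\lambda)^n+C_nK^{-n}$. Choose $K=\lambda^{1/4}$.

(b) We have $\|\Psi^*\hat\Gamma^*\Theta\hat\Gamma\Psi\|_1\le\|\Psi\|\,\|\Psi\|_{\HS}\,\hat\chi_2^{1/2}$, which is negligible in mean by Lemma \ref{lma:que}. The terms containing $R$ are negligible by the Cauchy--Schwarz inequality, because $\sum_p|\Theta_{pp}|\le2N$ and $N\E|u_p|^2\le C$.

(c) We may replace $|f_1|^2$ by $\beta(w_1)$. The resolvent identity and its reverse give
\[
|u_i|^2|v_j|^2\le CK^2d_id'_j\le CK^2\big[(d_i-X_i)(d'_j-Y_j)+X_id'_j+d_iY_j\big].
\]
The Schwarz--Pick lemma for $z\mapsto w$ gives $1-|w|^2\le CK(1-|w_1|^2)$, and so $\beta(w_1)\le CK\beta(w)$. By (F3), the last two terms in the bracket contribute in total at most $CK^3\E(g+g')$, evaluated at length $x_0$. This is negligible.

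By \eqref{rows} and Lemma \ref{lma:sup}, the first term in the bracket is $N^{-2}$ times a variable that is bounded in $L^2$. Every loop through the next vertex crosses the seam, so $|w_1|\le z_1$ by Schwarz's lemma. Since $\ell\ge1$, this gives $\beta(w_1)\le C\log N$. (At a vertex that closes a seam edge, the same holds with $z_1w_1$ in place of $w_1$.) There are $O(N^2)$ vertices, so this term contributes at most $C_K$ times the average over the vertices of
\[
(\log N)\,\Pb(|w_1|>\tfrac12)^{1/2}+\Pb(N^2|u_i|^2|v_j|^2>M)^{1/2}.
\]
By \eqref{tail} and the first moment bounds, this average is $O(N^{-1/4}\log N+M^{-1/4})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dmpk}}

By Theorem \ref{thm:ohm} and $g_n\le g$, it suffices to treat smooth, compactly supported functions $F$ of $g_1,\dots,g_n$. We regard $F$ as a function of the reflection matrix and first evaluate it at $r_1$. Its first three derivatives, in directions of trace norm one, are bounded uniformly in $N$. The form $\cB_r(V,W)$ is a finite sum of terms
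\[
c\Tr(VZ)\Tr(WZ')\qquad\text{and}\qquad c\Tr(VZWZ'),
\]
where $Z,Z'$ are polynomials in $r,r^*$ and $c$ is a derivative of $F$. Hence $|\cB_r(V,W)|\le C\|V\|_1\|W\|_1$, and $\cB_r$ is Lipschitz in $r$ for the trace norm.

Put $V_p=Nu_p^*u_p$ and $W_q=Nv_qv_q^*$. By (F3) and Taylor's formula, the next vertex changes $\E F$ by
\begin{equation}\label{taylor}
N^{-2}\E\big[\beta(w_1)\cB_{r_1}(V_i,W_j)\big]+O(\E\|\delta r\|^3).
\end{equation}
By Lemma \ref{lma:weak}(c), we may discard the event in that statement when summing over the vertices. The cubic terms then sum to $o(1)$, and each main term is $O(MN^{-2})$. It is therefore enough to identify the main term along bulk sequences, where $\beta(w_1)\to1/(\ell+1)$ in probability.

Pass to a subsequence along which all the local variables converge jointly in law, and write $\langle\cdot\rangle$ for means of the limits. By Lemma \ref{lma:weak}(a), cutoffs in $N|u_p|^2$ and $N|v_q|^2$ can be inserted and removed, uniformly in the sequence.

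We have $\cB_{r_1}(V,W_j)=\Tr(VZ)$ for a Hermitian matrix $Z$ with $\|Z\|\le CN|v_j|^2$. Resample a local vertex earlier than $i$. By \eqref{resample} and \eqref{causal}, $r_1$ changes by $O(1/N)$ in trace norm and $\sqrt Nv_j$ by $o(1)$, both in probability. After a continuous cutoff and the addition of a constant, Lemma \ref{lma:local} therefore applies to $Z$. Its reverse applies to the second argument in the same way. For local outputs $p$ before $i$ and local inputs $q$ after $j$, we get
\[
\langle\cB_{r_1}(V_i,W_j)\rangle=\theta^{-1}\langle\cB_{r_1}(V_p,W_q)\rangle .
\]
We average over $p$ and $q$ in long intervals. Since $\avg_{p\in I}V_p=t_1^*t_1+t_1^*\Theta t_1$, Lemma \ref{lma:weak}(a) and (b) turn the right side into $\theta^{-1}\langle\cB_{r_1}(t_1^*t_1,t_1't_1'^*)\rangle$. The last form is bounded, because $F$ has compact support. As $\theta(\ell+1)=\ell$, the total change of $\E F$ between the two lengths is
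\[
\frac1{\ell N^2}\sum_{\rm vertices}\E\,\cB_{r_1}(t_1^*t_1,t_1't_1'^*)+o(1).
\]

It remains to remove the damping. By (F2), the mean absorbed flux is at most $CK_1$, where $C$ does not depend on $K_1$. Up to an error $O(K_1)$, we may therefore replace the two arguments by $1-r_1^*r_1$ and $1-r_1r_1^*$. By \eqref{levi}, the summand becomes $\E\cL F$.

Apply Taylor's formula to $\cL F$. Within one layer, its mean varies by at most $C\sum\E\|\delta r\|^2$, and by (F3) these sums have a bounded total over all layers. So partial wires may be replaced by flat ones, and the sum becomes $\int_{s_0}^{s_1}\E\cL F\,ds+o(1)$.

Finally, let $P_{z_1}$ be the Poisson measure of the point $z_1$. Then
\[
\E\int\|S(e^{i\alpha})-S(z_1)\|_{\HS}^2\,P_{z_1}(d\alpha)=\E\Tr\big(1-S(z_1)^*S(z_1)\big)\le CK_1 .
\]
The power sums of $1-r_1^*r_1$ differ from those of $t_1^*t_1$ by at most a multiple of the absorbed flux. Since $S(e^{i\alpha})$ has the law of $S(1)$, the means of $F$ and $\cL F$ at $z_1$ differ from those at $z=1$ by $O(\sqrt{K_1})$, uniformly in $N$. Letting $K_1\to0$ proves the theorem. \qed

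\begin{thebibliography}{99}
\bibitem{ABJ} J. Asch, O. Bourget, A. Joye. Localization properties of the Chalker--Coddington model. arXiv:1001.3625.
\bibitem{BBdR} S. Bachmann, M. Butz, W. De Roeck. Disordered quantum wires: microscopic origins of the DMPK theory and Ohm's law. arXiv:1204.0823.
\bibitem{Bar} Yu. Baryshnikov. GUEs and queues. \emph{Probab. Theory Related Fields} 119, 2001.
\bibitem{Bee} C. W. J. Beenakker. Random-matrix theory of quantum transport. \emph{Rev. Mod. Phys.} 69, 1997.
\bibitem{CD} J. T. Chalker, A. Dohmen. Three-dimensional disordered conductors in a strong magnetic field: surface states and quantum Hall plateaus. \emph{Phys. Rev. Lett.} 75, 1995.
\bibitem{CGK} J.-M. Combes, F. Germinet, A. Klein. Generalized eigenvalue-counting estimates for the Anderson model. \emph{J. Stat. Phys.} 135, 2009.
\bibitem{CGS} I. Corwin, Y. Gu, E. Sorensen. Periodic Pitman transforms and jointly invariant measures. Preprint, 2024.
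\bibitem{D} O. N. Dorokhov. Transmission coefficient and the localization length of an electron in $N$ bound disordered chains. \emph{JETP Lett.} 36, 1982.
\bibitem{Dr} R. Drogin. Quantitative Furstenberg theory for large random matrices. arXiv:2608.22543.
\bibitem{GV} G. Gallavotti, E. Verboven. On the classical KMS boundary condition. \emph{Nuovo Cimento B} 28, 1975.
\bibitem{GSV} M. Gekhtman, M. Shapiro, A. Vainshtein. Poisson geometry of directed networks in an annulus. \emph{J. Eur. Math. Soc.} 14, 2012.
\bibitem{GR} P. Ghosal, G. Remy. Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices. arXiv:2611.15085.
\bibitem{Gr} A. Grabsch. Exact Lyapunov spectrum and localization length of the multichannel disordered Schr\"odinger equation. arXiv:2611.34455.
\bibitem{GRS1} I. A. Gruzberg, N. Read, S. Sachdev. Scaling and crossover functions for the conductance in the directed network model of edge states. arXiv:cond-mat/9612038.
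\bibitem{GRS2} I. A. Gruzberg, N. Read, S. Sachdev. Conductance and its universal fluctuations in the directed network model at the crossover to the quasi-one-dimensional regime. arXiv:cond-mat/9704032.
\bibitem{KN1} R. Killip, I. Nenciu. Matrix models for circular ensembles. \emph{Int. Math. Res. Not.}, 2004.
\bibitem{KN2} R. Killip, I. Nenciu. CMV: the unitary analogue of Jacobi matrices. \emph{Comm. Pure Appl. Math.} 60, 2007.
\bibitem{LS} P. A. Lee, A. D. Stone. Universal conductance fluctuations in metals. \emph{Phys. Rev. Lett.} 55, 1985.
\bibitem{MPK} P. A. Mello, P. Pereyra, N. Kumar. Macroscopic approach to multichannel disordered conductors. \emph{Ann. Physics} 181, 1988.
\bibitem{MS} P. A. Mello, A. D. Stone. Maximum-entropy model for quantum-mechanical interference effects in metallic conductors. \emph{Phys. Rev. B} 44, 1991.
\bibitem{Sep} T. Sepp\"al\"ainen. Scaling for a one-dimensional directed polymer with boundary conditions. \emph{Ann. Probab.} 40, 2012.
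\bibitem{VV} B. Valk\'o, B. Vir\'ag. Random Schr\"odinger operators on long boxes, noise explosion and the GOE. arXiv:0912.0097.
\bibitem{WW} D. Wang, T. Wolfs. Invariant pseudo-unitary matrix ensembles and local statistics and conductance fluctuations of the DMPK ensemble. arXiv:2610.27532.
\end{thebibliography}

\end{document}
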